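\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}

\title[Ehrhard and Brunn--Minkowski inequalities in hyperbolic space]{Ehrhard's inequality and the Brunn--Minkowski inequality for the first Dirichlet eigenvalue in hyperbolic space and in symmetric spaces of complex type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a sharp Ehrhard inequality for Brownian motion in hyperbolic space $\HH^n$, $n\geq3$, and in every symmetric space $G/U$ of a complex reductive group. Sets are added through their horospherical support functions, and horoballs give equality. From it we deduce Borell's concavity theorem for Dirichlet heat kernels and the Brunn--Minkowski inequality for the first Dirichlet eigenvalue, both in their Euclidean form. In particular, the heat kernel and the first eigenfunction of every bounded horo-convex domain in these spaces are $\log$-concave, whatever the rank. The proof rests on a cone of convex functions, defined by plurisubharmonicity, which is invariant under a nonlinear form of the heat equation.
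\end{abstract}

\maketitle

\section{Introduction}

How much of the convexity theory of the heat equation survives in negative curvature? In $\RR^n$ this theory has three layers. The first concerns one convex domain: by Brascamp and Lieb \cite{BL}, the positive solution of
\begin{equation}\label{eigen}
\begin{cases}
\Delta u=-\lambda(\Omega)u & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega
\end{cases}
\end{equation}
is $\log$-concave. The second allows the domain and the time to vary. It follows from \cite{BL} that $\lambda^{-1/2}$ is concave under Minkowski addition, and Borell \cite{B93,B00} proved that the Dirichlet heat kernel $p_\Omega$ makes $\sigma\log(\sigma^np_\Omega(\sigma^2,x,y))$ jointly concave in $\sigma,x,y$ and $\Omega$. The third and strongest is Ehrhard's inequality \cite{Eh}, in which the logarithm is replaced by the inverse of the standard normal distribution function $\Phi$. Borell \cite{B03} proved it by a parabolic maximum principle; see also \cite{BH}, and \cite{B07} for exit times.

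In hyperbolic space even the first layer fails for geodesically convex domains, as shown by Shih \cite{Sh} and by Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCN}. It has recently been recovered for horo-convex domains. Wei and Xiao \cite{WX} treated domains of small diameter, Dai, Ennis, Nguyen and Wei \cite{DENW} treated all smooth domains in $\HH^2$, and Zhang and Zhou \cite{ZZ} treated all smooth domains in $\HH^n$. These proofs are elliptic and concern a single domain in constant curvature. The parabolic method meets an obstruction found by Ishige, Takatsu and Tokunaga \cite{ITT}: the Dirichlet heat flow on a totally convex domain preserves no concavity property unless the domain is flat.

We show that all three layers nevertheless hold, with no correction for curvature, once half-spaces are replaced by horoballs. Throughout, $M$ is an $n$-dimensional space of one of the following kinds.
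\begin{itemize}
\item[(H)] $M=\HH^n$ with $n\geq3$.
\item[(C)] $M=G/U$ with an invariant metric, where $G$ is a connected complex reductive group and $U$ is a maximal compact subgroup.
\end{itemize}
The spaces in (C) are said to be of complex type. They include the positive definite Hermitian matrices $GL_k(\CC)/U(k)$, as well as $\HH^3=SL_2(\CC)/SU(2)$, $\RR^n$ and products of these.

Fix $o\in M$, and let $b_\xi$ be the Busemann function of a point $\xi$ at infinity, with $b_\xi(o)=0$. A closed set is \emph{horo-convex} if it is an intersection of horoballs $\{b_\xi\leq c\}$, and a domain is horo-convex if it is the interior of such a set. The horospherical support function of a nonempty set $A$ is $h_A(\xi)=\sup_Ab_\xi$. For $0<\theta<1$, define
\begin{equation}\label{sum}
A_\theta=\{x\in M:\ b_\xi(x)\leq(1-\theta)h_{A_0}(\xi)+\theta h_{A_1}(\xi)\ \text{for all }\xi\}.
\end{equation}
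For convex bodies in $\RR^n$ this is the Minkowski combination. In $\HH^n$ it corresponds to the limiting value $p=0$ in the $p$-sums of Li and Xu \cite{LX}. If $A_0=A_1$ is closed and horo-convex, then $A_\theta=A_0$. We write $\sigma_\theta=(1-\theta)\sigma_0+\theta\sigma_1$ for positive numbers $\sigma_0,\sigma_1$, and $\theta\mapsto x_\theta$ for the geodesic from $x_0$ to $x_1$.

Let $B_t$ be the Brownian motion on $M$ generated by $\Delta$. Our main result is the following Ehrhard inequality.

\begin{theorem}\label{ThmE}
Let $T\subset[0,1]$ be nonempty, and for closed $A\subset M$ put
$$S(\sigma,x,A)=\PP_x\big(B_{\sigma^2t}\in A\ \text{for all }t\in T\big).$$
Let $A_0,A_1$ be closed sets, $x_0,x_1\in M$ and $\sigma_0,\sigma_1>0$, and write $S_j=S(\sigma_j,x_j,A_j)$ for $j=0,\theta,1$. If $S_0,S_1>0$, then
\begin{equation}\label{Ehr}
\sigma_\theta\Phi^{-1}(S_\theta)\geq(1-\theta)\sigma_0\Phi^{-1}(S_0)+\theta\sigma_1\Phi^{-1}(S_1).
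\end{equation}
\end{theorem}

The choice $T=\{1\}$ gives the heat kernel measure, and $T=[0,1]$ gives the survival probability. The inequality is sharp. Indeed, $|\nabla b_\xi|=1$ and $\Delta b_\xi$ is constant, so $b_\xi(B_t)$ is Gaussian. Hence equality holds when $T=\{1\}$, $\sigma_0=\sigma_1$, $x_0=x_1$, and $A_0,A_1$ are horoballs with the same center.

We next state the hyperbolic form of Borell's theorem. For bounded domains $\Omega_0,\Omega_1$, we denote by $\Omega_\theta$ the interior of their combination \eqref{sum}.

\begin{theorem}\label{ThmB}
Let $\Omega_0,\Omega_1\subset M$ be bounded domains, and let $x_i,y_i\in\Omega_i$ and $\sigma_i>0$ for $i=0,1$. Then the numbers
$$K_j=\sigma_j\log\big(\sigma_j^n\,p_{\Omega_j}(\sigma_j^2,x_j,y_j)\big),\qquad j=0,\theta,1,$$
satisfy $K_\theta\geq(1-\theta)K_0+\theta K_1$.
\end{theorem}

For large times this becomes the Brunn--Minkowski inequality for the first eigenvalue.

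\begin{corollary}\label{CorBM}
For all bounded domains $\Omega_0,\Omega_1\subset M$,
$$\lambda(\Omega_\theta)^{-1/2}\geq(1-\theta)\lambda(\Omega_0)^{-1/2}+\theta\lambda(\Omega_1)^{-1/2}.$$
The number $1/2$ cannot be increased.
\end{corollary}

Taking $\Omega_0=\Omega_1$, we return to the first layer, which is now available in arbitrary rank.

\begin{corollary}\label{CorLC}
Let $\Omega\subset M$ be a bounded horo-convex domain.
\begin{itemize}
\item[(i)] For every $t>0$, $p_\Omega(t,\cdot,\cdot)$ is $\log$-concave on $\Omega\times\Omega$.
\item[(ii)] If $u>0$ solves \eqref{eigen}, then $\log u$ is strictly concave along every geodesic. In particular, $u$ has exactly one critical point.
\item[(iii)] If $n\geq3$ and $\mathcal{G}$ is the Green function of $\Omega$, then $\mathcal{G}^{-1/(n-2)}$ is convex on $\Omega\times\Omega$.
\end{itemize}
\end{corollary}

\begin{remark}
For smooth domains in $\HH^n$, part (ii) is due to Zhang and Zhou \cite{ZZ}. They also prove that the Hessian is definite and estimate the curvature of level sets, which we do not attempt. Our method does not cover $\HH^2$ or the symmetric spaces of the remaining real simple groups.
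\end{remark}

Here is the idea of the proof. In $\HH^3$, the argument of \cite{ZZ} controls $v=-\log u$ through the inequality $\nabla^2v(\nabla v,\nabla v)\leq\det\nabla^2v$. Our starting point is that this inequality says precisely that $v$ lifts to a plurisubharmonic function on $SL_2(\CC)$. The link between convexity on $G/U$ and plurisubharmonicity on $G$ is classical \cite{AL}. The minimum principles of Kiselman \cite{Ki} and Loeb \cite{Lo} and the complex Pr\'ekopa theorem of Berndtsson \cite{Be} suggest that the second notion behaves better than the first. We show that it is preserved by the equation for $\Phi^{-1}$ of a caloric function, even when the data and the time scale depend on a parameter. For $n\geq4$ we impose the condition on every totally geodesic $\HH^3\subset\HH^n$, and prove that each normal direction contributes with the right sign. The use of $\Phi^{-1}$ in a maximum principle and of $\sqrt t$ as a convexity variable are both taken from Borell \cite{B93,B03}.

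Section \ref{S2} introduces the cone of functions and the flow. The computation at a point where the cone condition degenerates is carried out in Section \ref{S3} for case (C) and in Section \ref{S4} for case (H). Section \ref{S5} contains the maximum principle and the proofs of the results above.

\section{Preliminaries}\label{S2}

Let $I\supset[0,1]$ be a bounded open interval, and let $\sigma(s)=(1-s)\sigma_0+s\sigma_1$ be positive on $\bar I$. For functions on $M\times I$, the symbols $\nabla$ and $\Delta$ refer to $M$, while $\nabla^2$ is the Hessian of the product $M\times I$.

\subsection{Geometry of the spaces of complex type}

In case (C), write $\mathfrak g=\mathfrak u\oplus\mathfrak p$ with $\mathfrak p=i\mathfrak u$, and identify $\mathfrak p$ with the tangent space at $o=eU$. The formula
$$X\times Y=-i[X,Y],\qquad X,Y\in\mathfrak p,$$
defines a $G$-invariant product on $TM$, and $\langle X\times Y,Z\rangle$ is alternating. The curvature tensor satisfies $R(X,P)P=-[[X,P],P]=P\times(P\times X)$. On $\HH^3$ this product is therefore the usual cross product for one of the two orientations.

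By a \emph{leaf} we mean $M$ itself in case (C). In case (H), a leaf is a totally geodesic $\HH^3\subset\HH^n$ together with an isometric identification with $SL_2(\CC)/SU(2)$. In both cases put $A_P=(-R(\cdot,P)P)^{1/2}$ for $P\in T_xM$. If $X,Y\in T_xM$ are tangent to a leaf, then
\begin{equation}\label{AP}
2|\langle P,X\times Y\rangle|\leq\langle A_PX,X\rangle+\langle A_PY,Y\rangle.
\end{equation}
In case (C), this holds because $A_P$ is the absolute value of the skew map $P\times\cdot$. In case (H), it holds because $A_P$ is $|P|$ times the projection onto $P^\perp$. Finally, the Jacobi equation of a symmetric space gives
\begin{equation}\label{Jac}
\nabla^2b_\xi=A_{\nabla b_\xi},\qquad \nabla^2\varrho=A_{\nabla\varrho}\coth A_{\nabla\varrho},\quad\text{where }\varrho=\tfrac12d(o,\cdot)^2.
\end{equation}

\subsection{Admissible functions}

Let $X,Y$ be tangent to a leaf at $x$, and let $\hat X=X+\alpha\partial_s$ and $\hat Y=Y+\beta\partial_s$. The associated \emph{test operator} at $(x,s)$ is
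\begin{equation}\label{test}
DV=\nabla^2V(\hat X,\hat X)+\nabla^2V(\hat Y,\hat Y)+2\langle\nabla V,X\times Y\rangle,
\end{equation}
and we set $|D|=|\hat X|^2+|\hat Y|^2$. A smooth function $V$ on $M\times I$ is \emph{admissible at $s_0$} if $DV\geq0$ for all test operators at all points of $M\times\{s_0\}$. It is \emph{admissible} if this holds for every $s_0$. Taking $\hat Y=0$ shows that admissible functions are convex on $M\times I$. In case (H), any three tangent vectors at a point are tangent to a leaf, so admissibility means that
\begin{equation}\label{wedge}
\nabla^2V(\hat X,\hat X)+\nabla^2V(\hat Y,\hat Y)\geq2|X\wedge Y\wedge\nabla V|\quad\text{for all }\hat X,\hat Y.
\end{equation}
For $V$ independent of $s$ with positive Hessian on $M$, this is the condition $\phi\leq1$ on the auxiliary function of \cite{ZZ}. We shall not use that fact.

The chain rule reads
\begin{equation}\label{chain}
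Df(V^1,\dots,V^l)=\sum_jf_jDV^j+\sum_{j,k}f_{jk}\big(\hat XV^j\,\hat XV^k+\hat YV^j\,\hat YV^k\big).
\end{equation}
Thus $f(s,V^1,\dots,V^l)$ is admissible if the $V^j$ are admissible and $f$ is smooth, convex and nondecreasing in each $V^j$. We fix a regularized maximum $\rmax(a,b)\geq\max(a,b)$ which is smooth, convex, nondecreasing, and equal to $\max(a,b)$ when $|a-b|\geq1$. We choose it so that $\rmax(a+c,b+c)=\rmax(a,b)+c$.

\begin{lemma}\label{Levi}
In case (C), let $V^\sharp(g,z)=V(gU,\operatorname{Re}z)$. For the test operator \eqref{test} at $(o,s)$,
$$DV=4\partial_\zeta\partial_{\bar\zeta}\big|_{\zeta=0}\,V^\sharp\big(\exp(\zeta(X+iY)),\,s+\zeta(\alpha+i\beta)\big).$$
Consequently, $V$ is admissible at $s_0$ if and only if the Levi form of $V^\sharp$ is nonnegative at all points of $G\times\{s_0\}$.
\end{lemma}

\begin{proof}
Since $iY\in\mathfrak u$, the Campbell--Hausdorff formula gives, for real $t$,
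$$\exp(t(X+iY))U=\exp\big(tX+\tfrac12t^2X\times Y+O(t^3)\big)U.$$
The second derivative in $\operatorname{Re}\zeta$ is therefore $\nabla^2V(\hat X,\hat X)+\langle\nabla V,X\times Y\rangle$. For $\operatorname{Im}\zeta$, replace $(\hat X,\hat Y)$ by $(-\hat Y,\hat X)$. The last assertion follows because left translations are holomorphic and induce isometries of $M$.
\end{proof}

\subsection{Auxiliary functions}

The following examples supply our initial data and our barrier.

\begin{lemma}\label{examples}
\leavevmode
\begin{itemize}
\item[(i)] If $c(s)$ is affine, then $b_\xi(x)-c(s)$ is admissible.
\item[(ii)] $D\big(d(o,x)^2+(s-s_0)^2\big)>0$ whenever $|D|>0$.
\item[(iii)] If $s\mapsto y_s$ is a geodesic and $\varepsilon>0$, then $(\varepsilon^2\sigma(s)^2+d(x,y_s)^2)^{1/2}$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from \eqref{AP}, \eqref{Jac} and $a\coth a>a$. For (iii), by \eqref{chain} and continuity it suffices to show that $d=d(x,y_s)$ satisfies $Dd\geq0$ where $d>0$.

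In case (C), the continuous function $d(o,gU)=\sup_\xi b_\xi(gU)$ is plurisubharmonic on $G$ by (i). If $y_s=g_0\exp(sE)U$ with $E\in\mathfrak p$, then $d^\sharp(g,z)=d(o,\exp(-zE)g_0^{-1}gU)$. This is plurisubharmonic, and Lemma \ref{Levi} applies.

In case (H), let a prime denote the component orthogonal to $\nabla d$, and let $E$ be the parallel transport of $\dot y_s$ to $x$. The second variation formula gives
$$\nabla^2d(\hat X,\hat X)=\coth d\,(|X'|^2+\alpha^2|E'|^2)-\frac{2\alpha\langle X',E'\rangle}{\sinh d}\geq\langle QX',X'\rangle,$$
where $Q$ equals $\tanh d$ on $\RR E'$ and $\coth d$ on its orthogonal complement. The product of any two eigenvalues of $Q$ is at least $1$. Hence
$$\langle QX',X'\rangle+\langle QY',Y'\rangle\geq2|Q^{1/2}X'\wedge Q^{1/2}Y'|\geq2|X'\wedge Y'|,$$
which is \eqref{wedge}.
\end{proof}

We call a smooth function \emph{tame} if each of its covariant derivatives of positive order is bounded on $M$, locally uniformly in $s$. Lower bounds are also understood to be locally uniform in $s$. Busemann functions are tame, because the stabilizer of $\xi$ acts transitively on $M$ and changes $b_\xi$ only by constants.

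\subsection{A nonlinear form of the heat equation}

To obtain global bounds, we replace one Gaussian tail by an exponential tail. For $R\geq1$, choose a smooth, concave, nondecreasing function $\kappa$ which equals $r$ for $r\leq R$ and equals a constant $m$ for $r\geq R+1$. Let $\Theta=\Theta_R$ be the decreasing diffeomorphism from $\RR$ onto $(0,1)$ with $\Theta''=-\kappa\Theta'$. By dominated convergence, $\Theta_R\to1-\Phi$, so that
\begin{equation}\label{Rlimit}
\Theta_R^{-1}\to-\Phi^{-1}\quad\text{pointwise as }R\to\infty.
\end{equation}
With $P_t=e^{t\Delta}$, define
$$\mathcal T_tw_0=\sigma\,\Theta^{-1}\big(P_{\sigma^2t}\,\Theta(w_0/\sigma)\big).$$
Then $w=\mathcal T_tw_0$ solves
\begin{equation}\label{flow}
w_t=\cN(w):=\sigma^2\Delta w-k(w,\sigma)|\nabla w|^2,\qquad k(w,\sigma)=\sigma\kappa(w/\sigma).
\end{equation}
The function $k$ is jointly concave, since $\kappa$ is concave.

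\begin{lemma}\label{regular}
If $w_0$ is tame and bounded below, then so is $\mathcal T_tw_0$. It is smooth in $(x,s,t)$ for $t\geq0$, and the bounds, including those for time derivatives, are uniform for bounded $t$.
\end{lemma}

\begin{proof}
The map $\ell=-m^{-1}\log\Theta$ is an increasing diffeomorphism from $\RR$ onto $(0,\infty)$, and $\ell(r)-r$ is constant for large $r$. Hence $w$ is tame and bounded below if and only if $\sigma\ell(w/\sigma)$ is tame and has a positive lower bound. Put $W_0=\sigma\ell(w_0/\sigma)$ and
$$W(\cdot,t)=-\frac\sigma m\log P_te^{-mW_0/\sigma},$$
so that $\sigma\ell(\mathcal T_tw_0/\sigma)=W(\cdot,\sigma^2t)$. The lower bound of $W_0$ clearly passes to $W$.

Let $\Gamma=G$ in case (C) and $\Gamma=SO_0(n,1)$ in case (H). Let $\nu_t$ be the probability measure on $\Gamma$ obtained by lifting the heat kernel measure at $o$ with the Haar measure of the stabilizer. Then
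$$W(go,s,t)=W_0(go,s)-\frac\sigma m\log\int_\Gamma\exp\Big(-\frac m\sigma\big[W_0(gao,s)-W_0(go,s)\big]\Big)\dd\nu_t(a).$$
The bracket is $O(d(o,ao))$. Its derivatives in $s$ and along left-invariant fields in $g$ are $O(e^{Cd(o,ao)})$, because $\|\mathrm{Ad}\,a^{-1}\|\leq Ce^{Cd(o,ao)}$. All exponential moments of $d(o,ao)$ under $\nu_t$ are bounded for bounded $t$. So the integral stays between two positive constants, and its derivatives in $(g,s)$ are bounded and continuous in $t\geq0$. The equation $W_t=\Delta W-(m/\sigma)|\nabla W|^2$ then controls the time derivatives.
\end{proof}

\section{The case of complex type}\label{S3}

We compute how the two parts of \eqref{flow} act at a point where admissibility degenerates.

\begin{proposition}\label{contactC}
Let $M=G/U$, and let $V$ be admissible at $s_0$. If a test operator $D$ at $(x_0,s_0)$ satisfies $DV=0$, then
\begin{equation}\label{first}
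\hat X|\nabla V|^2=\hat Y|\nabla V|^2=D|\nabla V|^2=0
\end{equation}
and
\begin{equation}\label{second}
D(\sigma^2\Delta V)\geq0.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $x_0=o$. Let $E_1,\dots,E_n$ be an orthonormal basis of $\mathfrak p$, viewed as real left-invariant vector fields on $G$. Then
$$(|\nabla V|^2)^\sharp=\sum_j(E_jV^\sharp)^2,\qquad(\Delta V)^\sharp=\sum_jE_j^2V^\sharp.$$
Let $\cZ$ be the holomorphic vector field with flow
$$(g,z)\mapsto\big(\exp(\zeta(X+iY))g,\ z+\zeta(\alpha+i\beta)\big).$$
It commutes with each $E_j$. At $(e,s_0)$, every function $f$ on $M\times I$ satisfies $2\cZ f^\sharp=\hat Xf+i\hat Yf$ and $4\cZ\bar\cZ f^\sharp=Df$.

By Lemma \ref{Levi}, $\cZ\bar\cZ V^\sharp$ is nonnegative on $G\times\{s_0\}$ and vanishes at $(e,s_0)$. At that point we therefore have
$$\cZ\bar\cZ(E_jV^\sharp)=E_j(\cZ\bar\cZ V^\sharp)=0.$$
Write $E_j=Z_j+\bar Z_j$ with $Z_j$ holomorphic. The left-invariant field of $iE_j\in\mathfrak u$ annihilates $V^\sharp$, so $E_jV^\sharp=2\bar Z_jV^\sharp$. At $(e,s_0)$, the vector $\cZ$ is a null vector of a nonnegative Levi form, whence
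$$\cZ(E_jV^\sharp)=2\cZ\bar Z_jV^\sharp=0.$$
Since $E_jV^\sharp$ is real, these two identities prove \eqref{first}.

For \eqref{second}, extend $\sigma$ to a complex affine function. For real $r$, the map
$$F_r(g,z)=\big(g\exp(r\sigma(z)E_j),z\big)$$
is holomorphic and preserves $G\times\{s_0\}$. As $\exp(i\RR E_j)\subset U$,
$$V^\sharp\circ F_r(g,z)=V^\sharp\big(g\exp(r\sigma(\operatorname{Re}z)E_j),z\big).$$
The function $r\mapsto\cZ\bar\cZ(V^\sharp\circ F_r)(e,s_0)$ is nonnegative and vanishes at $r=0$. Its second derivative there is $\cZ\bar\cZ\big(\sigma(\operatorname{Re}z)^2E_j^2V^\sharp\big)$, which is thus nonnegative. Summation over $j$ gives \eqref{second}.
\end{proof}

\section{The higher-dimensional hyperbolic case}\label{S4}

In $\HH^n$ we apply Proposition \ref{contactC} on one leaf and treat the normal directions separately.

\begin{proposition}\label{contactH}
Let $M=\HH^n$ with $n\geq3$, and let $V$ be admissible at $s_0$. Suppose that $DV=0$ for some test operator at $(x_0,s_0)$ with $|D|>0$. Then $D$ can be chosen so that, in addition, \eqref{first} and \eqref{second} hold.
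\end{proposition}

\begin{proof}
We use the hyperboloid model. Let $N$ be the leaf of $D$. The unit normals $e$ of $N$ at $x_0$ extend as constant vectors of $\RR^{n,1}$, and these are parallel along $N$. For an orthonormal basis of normals, on $N\times I$ we have
$$|\nabla V|^2=|\nabla^NV|^2+\sum_eV_e^2,\qquad\Delta V=\Delta_NV+\sum_eV_{ee}.$$
Proposition \ref{contactC} applies to the restriction of $V$ to $N\times I$. It is therefore enough to choose $D$ so that every unit normal $e$ satisfies
\begin{equation}\label{normal1}
V_e=\nabla^2V(\hat X,e)=\nabla^2V(\hat Y,e)=0\quad\text{at }(x_0,s_0)
\end{equation}
and $D(\sigma^2V_{ee})\geq0$.

To study the last inequality, define $\Psi_r:N\times I\to M\times I$ by
$$\Psi_r(x,s)=\Big(\cosh\frac{r\sigma(s)}{\sigma(s_0)}\,x+\sinh\frac{r\sigma(s)}{\sigma(s_0)}\,e,\ s\Big),$$
and put $\psi(r)=D(V\circ\Psi_r)$. Then $\psi(0)=0$ and $\psi''(0)=\sigma(s_0)^{-2}D(\sigma^2V_{ee})$. So it suffices to prove \eqref{normal1} and
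\begin{equation}\label{normal2}
\psi(r)\geq-C|r|^3\quad\text{for small }r.
\end{equation}

Put $\rho=\sigma'/\sigma(s_0)$ and $e^r=\sinh r\,x_0+\cosh r\,e$. The image under $\Psi_r$ of the geodesic with initial velocity $\hat X$ has velocity
$$\hat X_r=X_r+\alpha\partial_s,\qquad X_r=\cosh r\,X+\alpha\rho r\,e^r,$$
and covariant acceleration $-|X|^2\sinh r\cosh r\,e^r+2\alpha\rho r\sinh r\,X$. Defining $\hat Y_r$ and $Y_r$ in the same way, we obtain
\begin{equation}\label{psi}
\psi(r)=\nabla^2V(\hat X_r,\hat X_r)+\nabla^2V(\hat Y_r,\hat Y_r)+\langle\nabla V,W_r\rangle.
\end{equation}
Here the right side is evaluated at $\Psi_r(x_0,s_0)$, and
$$W_r=2\cosh r\,X\times Y-(|X|^2+|Y|^2)\sinh r\cosh r\,e^r+2\rho r\sinh r\,(\alpha X+\beta Y).$$
For an orthonormal basis $e_1,e_2,e_3$ of $T_{x_0}N$, we denote by $V_1(r),V_2(r),V_3(r),V_e(r)$ the components of $\nabla V$ at that point along $e_1,e_2,e_3,e^r$. When no argument is shown, $r=0$. Since $\nabla^2V\geq0$ and $DV=0$, only two cases can occur.

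\medskip
\textbf{Case 1.} $\langle\nabla V,X\times Y\rangle<0$. A rotation of the pair $(\hat X,\hat Y)$ does not change $D$. We may thus assume that
$$X=l_1e_1,\quad Y=l_2e_2,\quad X\times Y=-l_1l_2e_3,\quad l_1\geq l_2>0.$$
Then $V_3>0$. Set $\tau=l_1/l_2\geq1$. Comparing $DV=0$ with \eqref{wedge} shows that $\nabla V$ is tangent to $N$. Replacing $\hat Y$ by $\hat Y+\varepsilon e$ in \eqref{wedge} now gives
$$2\varepsilon\nabla^2V(\hat Y,e)+\varepsilon^2V_{ee}\geq2l_1\Big(\sqrt{l_2^2V_3^2+\varepsilon^2(V_2^2+V_3^2)}-l_2V_3\Big).$$
It follows that $\nabla^2V(\hat Y,e)=0$ and
\begin{equation}\label{Vee}
V_{ee}\geq\tau\Big(V_3+\frac{V_2^2}{V_3}\Big).
\end{equation}
Varying $\hat X$ instead gives $\nabla^2V(\hat X,e)=0$. This proves \eqref{normal1}.

Let $a_1=\alpha\rho/l_1$, $a_2=\beta\rho/l_2$ and $\mu=V_{ee}-a_1V_1-a_2V_2$. Note that $V_e(r)=rV_{ee}+O(r^2)$. Consider the four components of $X_r\wedge Y_r\wedge\nabla V/(l_1l_2)$ formed from $e_1,e_2,e_3,e^r$. One of them is $\cosh^2r\,V_3(r)$. Up to signs and errors $O(r^2)$, the others are $r\mu$, $ra_1V_3$ and $ra_2V_3$. Hence
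$$\frac{2|X_r\wedge Y_r\wedge\nabla V|}{l_1l_2}\geq2\cosh^2r\,V_3(r)+r^2\Big(\frac{\mu^2}{V_3}+(a_1^2+a_2^2)V_3\Big)-C|r|^3.$$
On the other hand,
$$\frac{\langle\nabla V,W_r\rangle}{l_1l_2}=-2\cosh r\,V_3(r)+r^2\Big(2\tau a_1V_1+\frac{2a_2V_2}{\tau}-\Big(\tau+\frac1\tau\Big)V_{ee}\Big)+O(r^3).$$
By \eqref{wedge} and \eqref{psi}, we get $\psi(r)\geq l_1l_2Qr^2-C|r|^3$, where
$$Q=(1+a_1^2+a_2^2)V_3+\frac{\mu^2}{V_3}+2\tau a_1V_1+\frac{2a_2V_2}{\tau}-\Big(\tau+\frac1\tau\Big)V_{ee}.$$
Put $\delta=\tau-1/\tau\geq0$. We use in turn $\mu^2/V_3\geq2\tau\mu-\tau^2V_3$, then \eqref{Vee}, and then $\tau\geq\delta$:
\begin{align*}
Q&\geq\delta(V_{ee}-\tau V_3)+a_2^2V_3-2\delta a_2V_2\\
&\geq\delta\tau\frac{V_2^2}{V_3}+a_2^2V_3-2\delta a_2V_2\ \geq\ \frac{(a_2V_3-\delta V_2)^2}{V_3}\ \geq\ 0.
\end{align*}
This proves \eqref{normal2}.

\medskip
\textbf{Case 2.} $\langle\nabla V,X\times Y\rangle=0$. Then $\hat X$ and $\hat Y$ lie in the kernel of $\nabla^2V$, and one of them is nonzero. We may replace $D$ by an operator with $\hat X\neq0$ in that kernel and $\hat Y=0$. The leaf $N$ can then be any leaf through $x_0$ tangent to $X$.

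If $X=0$, choose $N$ tangent to $\nabla V$. Then \eqref{normal1} holds, and $\psi\geq0$ because $W_r=0$.

Otherwise, rescale so that $X=e_1$ is a unit vector. Applying \eqref{wedge} to $\hat X$ and $\varepsilon E$, with $\varepsilon\to0$, shows that $e_1\wedge E\wedge\nabla V=0$ for every $E\in T_{x_0}M$. As $n\geq3$, we obtain $\nabla V=V_1e_1$, and \eqref{normal1} follows. Let $e_2$ minimize $\nabla^2V(e_2,e_2)$ among unit vectors of $T_{x_0}M$ orthogonal to $e_1$, and choose $N$ tangent to $e_1,e_2$. Then $V_{ee}\geq V_{22}$. Inequality \eqref{wedge} for the pair $\hat X_r,\ re_2$ gives
$$\nabla^2V(\hat X_r,\hat X_r)+r^2V_{22}\geq2r^2(V_{ee}-\alpha\rho V_1)-C|r|^3.$$
Also $\langle\nabla V,W_r\rangle=r^2(2\alpha\rho V_1-V_{ee})+O(r^3)$. Therefore
$$\psi(r)\geq r^2(V_{ee}-V_{22})-C|r|^3,$$
which proves \eqref{normal2}.
\end{proof}

\section{Proofs of the main results}\label{S5}

\subsection{A maximum principle}

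Suppose that $DV=0$ and that \eqref{first} and \eqref{second} hold. By \eqref{chain} and the concavity of $k$, we have $D\,k(V,\sigma)\leq0$. The product rule then yields
\begin{equation}\label{null}
D\cN(V)=D(\sigma^2\Delta V)-|\nabla V|^2D\,k(V,\sigma)\geq0.
\end{equation}
This plays the role of the null eigenvector condition in Hamilton's maximum principle for tensors \cite{Ha}.

\begin{proposition}\label{MP}
If $w_0$ is admissible, tame and bounded below, then $w=\mathcal T_tw_0$ is admissible for every $t\geq0$.
\end{proposition}

\begin{proof}
Fix $s_0\in I$ and $t_*>0$. Let $\mathcal D$ be the set of test operators with $|D|=1$ at points of $M\times\{s_0\}$. It is invariant under the transitive group $\Gamma$ of Lemma \ref{regular}, and the part of it over any compact set is compact. By Lemma \ref{examples}(ii) and \eqref{chain}, there is a positive, convex and rapidly increasing function $f$ such that $q=f(d(o,x)^2+(s-s_0)^2)$ satisfies
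$$Dq\geq1+d(o,x)\quad\text{for every }D\in\mathcal D\text{ at }(x,s_0).$$
Let $C_0$ be the maximum of $Dq$ over the operators $D\in\mathcal D$ at $(o,s_0)$. For a constant $L>0$ to be chosen, set
$$\eta=\sup\Big\{-e^{-Lt}\,\frac{D(w(t)\circ g)}{Dq}:\ D\in\mathcal D,\ g\in\Gamma,\ 0\leq t\leq t_*\Big\}.$$
Lemma \ref{regular} shows that $\eta<\infty$. We assume that $\eta>0$ and derive a contradiction. All constants $C_i$ below are independent of $L$.

We first arrange that the supremum is attained. Moving an arbitrary point to $o$ shows that $-Dw(t)\leq C_0\eta e^{Lt}$ for all $D\in\mathcal D$. A maximizing sequence $(D_j,g_j,t_j)$ therefore satisfies $D_jq\leq2C_0$ for large $j$. After passing to a subsequence, $t_j\to t_0$ and $D_j$ converges to an operator at a point $(x_0,s_0)$ with $d(o,x_0)\leq2C_0$.

If $w(g_jo,s_0,0)$ is bounded along a subsequence, Lemma \ref{regular} gives a locally smooth limit $\bar w$ of $w\circ g_j$, which solves \eqref{flow}. Otherwise these numbers tend to $+\infty$, and we subtract them before taking the limit. In that case $\bar w$ solves \eqref{flow} with $k=m\sigma$, for which \eqref{null} remains valid. In both cases the derivatives of $\bar w$ obey the same bounds as those of $w$. Moreover,
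\begin{equation}\label{touch}
D\bar w(t)+\eta e^{Lt}Dq\geq0\quad\text{for all }D\in\mathcal D\text{ and }t\in[0,t_*],
\end{equation}
with equality for $t=t_0$ and some $D$ at $(x_0,s_0)$. Since $\bar w(0)$ is admissible, $t_0>0$. The equality also shows that $\varepsilon:=\eta e^{Lt_0}\leq C_1$.

Apply Proposition \ref{contactC} or \ref{contactH} to $V=\bar w(t_0)+\varepsilon q$. By \eqref{null}, there is $D\in\mathcal D$ at $(x_0,s_0)$ with $DV=0$ and $D\cN(V)\geq0$. The derivatives of $\bar w$ are bounded, $x_0$ lies in a fixed compact set, and $k$ and its derivatives are bounded on the relevant range. Hence
$$D\cN(\bar w(t_0))\geq D\cN(V)-C_2\varepsilon\geq-C_2\varepsilon.$$
For this $D$, the left side of \eqref{touch} vanishes at $t_0>0$, so its time derivative there is nonpositive. Thus
$$0\geq D\cN(\bar w(t_0))+L\varepsilon Dq\geq(L-C_2)\varepsilon.$$
This is impossible when $L>C_2$.
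\end{proof}

\subsection{Proof of Theorem \ref{ThmE}}

We first treat finitely many constraints.

\begin{proposition}\label{finite}
Let $F_1,\dots,F_l$ be tame admissible functions, let $0\leq t_1\leq\dots\leq t_l$, and put
$$S_s=\PP_{x_s}\big(F_j(B_{\sigma(s)^2t_j},s)\leq0\ \text{for }j=1,\dots,l\big).$$
If $S_0,S_1>0$, then \eqref{Ehr} holds.
\end{proposition}

\begin{proof}
Set $t_0=0$. For $L>0$, define $w_{l+1}=-L$ and
$$w_j=\mathcal T_{t_j-t_{j-1}}\rmax\big(w_{j+1},\,LF_j-\sqrt L\big),\qquad j=l,\dots,1.$$
By \eqref{chain}, Lemma \ref{regular} and Proposition \ref{MP}, each $w_j$ is tame, bounded below and admissible. In particular, $s\mapsto w_1(x_s,s)$ is convex.

As $L\to\infty$, the function $LF_j-\sqrt L$ tends to $-\infty$ on $\{F_j\leq0\}$ and to $+\infty$ elsewhere. Consequently,
$$\Theta\Big(\frac{\rmax(w_{j+1},LF_j-\sqrt L)}{\sigma}\Big)-\mathbf 1_{\{F_j\leq0\}}\,\Theta\Big(\frac{w_{j+1}}{\sigma}\Big)\to0$$
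pointwise. Backward induction, dominated convergence and the Markov property give $\Theta(w_1(x_s,s)/\sigma(s))\to S_s$. Therefore
$$\sigma_\theta\Theta^{-1}(S_\theta)\leq(1-\theta)\sigma_0\Theta^{-1}(S_0)+\theta\sigma_1\Theta^{-1}(S_1),$$
where the terms on the right lie in $[-\infty,\infty)$. Now let $R\to\infty$ and use \eqref{Rlimit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmE}]
We may assume that $A_\theta\neq M$. By the Lindel\"of property, $A_\theta$ is cut out by countably many of the inequalities in \eqref{sum}, each with finite $h_{A_0}(\xi)$ and $h_{A_1}(\xi)$. For these $\xi$, the functions
$$F_\xi(x,s)=b_\xi(x)-(1-s)h_{A_0}(\xi)-sh_{A_1}(\xi)$$
are tame and admissible. Enumerate the pairs $(\xi,t)$ with $t$ in a countable dense subset of $T$, and apply Proposition \ref{finite} to the first $l$ pairs, arranged in order of time. For $s=0,1$, the resulting probabilities are at least $S(\sigma_s,x_s,A_s)$. For $s=\theta$, they decrease to $S(\sigma_\theta,x_\theta,A_\theta)$ as $l\to\infty$, because Brownian paths are continuous. This proves \eqref{Ehr}.
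\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}

The set $\Omega_\theta$ is bounded and convex. It contains $x_\theta$ and $y_\theta$, because Busemann functions are convex and $1$-Lipschitz. We add one constraint to the preceding proof, in order to localize the endpoint of the path.

For $\varepsilon>0$, the function
$$F(x,s)=\big(\varepsilon^2\sigma(s)^2+d(x,y_s)^2\big)^{1/2}-\sqrt2\,\varepsilon\sigma(s)$$
is admissible by Lemma \ref{examples}, and $F\leq0$ exactly when $d(x,y_s)\leq\varepsilon\sigma(s)$. To make it tame, choose Busemann functions $b_1,\dots,b_{2n}$ whose gradients at $o$ are the vectors of an orthonormal basis and their negatives. By convexity, $\max_jb_j\geq d(o,\cdot)/\sqrt n$. The function $\Lambda=2\sqrt n\log\sum_je^{b_j}-C$ is tame and admissible. For large $C$, we have $\Lambda\leq F-1$ on $\{F\leq0\}$, while $\Lambda\geq F+1$ outside a compact subset of $M$. Thus $\rmax(F,\Lambda)$ is tame and admissible, and it is nonpositive exactly where $F$ is.

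We repeat the proof of Theorem \ref{ThmE} with $T=[0,1]$, $A_i=\bar\Omega_i$ and this extra constraint at $t=1$. It gives \eqref{Ehr} for
$$S_j=\PP_{x_j}\big(B_t\in A_j\text{ for }0\leq t\leq\sigma_j^2,\ \ d(B_{\sigma_j^2},y_j)\leq\varepsilon\sigma_j\big).$$
Since $\Phi$ is $\log$-concave, the function $(\sigma,z)\mapsto\sigma\log\Phi(z/\sigma)$ is concave, and it is increasing in $z$. Hence
\begin{equation}\label{logS}
\sigma_\theta\log S_\theta\geq(1-\theta)\sigma_0\log S_0+\theta\sigma_1\log S_1.
\end{equation}
Let $\omega_n$ be the volume of the Euclidean unit ball. As $\varepsilon\to0$,
$$S_j\geq\int_{d(y,y_j)\leq\varepsilon\sigma_j}p_{\Omega_j}(\sigma_j^2,x_j,y)\,\dd y=(1+o(1))\,\omega_n\varepsilon^n\sigma_j^n\,p_{\Omega_j}(\sigma_j^2,x_j,y_j).$$
For $j=\theta$ the inequality is an equality. Indeed, the convex set $A_\theta$ satisfies the exterior cone condition, so a path which reaches its boundary almost surely leaves it at once. The terms containing $\log(\omega_n\varepsilon^n)$ cancel in \eqref{logS}, and letting $\varepsilon\to0$ completes the proof. \qed

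\subsection{Proofs of the corollaries}

We use the standard limit
\begin{equation}\label{large}
e^{\lambda(\Omega)t}p_\Omega(t,x,y)\to u(x)u(y)\quad\text{as }t\to\infty,
\end{equation}
where $u>0$ is the first eigenfunction normalized in $L^2$.

\begin{proof}[Proof of Corollary \ref{CorBM}]
Put $r_i=\lambda(\Omega_i)^{-1/2}$ and $r_\theta=(1-\theta)r_0+\theta r_1$. Apply Theorem \ref{ThmB} with $\sigma_i=Lr_i$, divide by $L^3$ and let $L\to\infty$. By \eqref{large}, we obtain $r_\theta^3\lambda(\Omega_\theta)\leq r_\theta$, as required.

A ball of radius $r$ centered at $o$ has support function $r$. So the combination of two such balls is the ball with the combined radius. Its eigenvalue is asymptotic to a multiple of $r^{-2}$ as $r\to0$, and hence $\lambda^{-\gamma}$ is not concave in $r$ when $\gamma>1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorLC}]
Part (i) is Theorem \ref{ThmB} with $\Omega_0=\Omega_1=\Omega$ and $\sigma_0=\sigma_1$. By \eqref{large}, $\log u$ is concave. Along any chord of $\Omega$ it is real analytic and tends to $-\infty$ at the ends, so it is affine on no subinterval. This proves (ii).

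For (iii), we use the usual transport proof of one-dimensional Pr\'ekopa--Leindler inequalities. By continuity, we may assume that $x_i\neq y_i$ for $i=0,1$. Put $g_j(\sigma)=\sigma^np_\Omega(\sigma^2,x_j,y_j)$, so that
$$\mathcal G(x_j,y_j)=2\int_0^\infty\sigma^{1-n}g_j(\sigma)\,\dd\sigma.$$
For $i=0,1$, write $\mathcal G(x_i,y_i)=a_i^{2-n}$, and define an increasing diffeomorphism $\sigma_i:(0,1)\to(0,\infty)$ by $2\sigma_i^{1-n}g_i(\sigma_i)\sigma_i'=a_i^{2-n}$. Let $\mu_0=(1-\theta)\sigma_0/\sigma_\theta$ and $\mu_1=\theta\sigma_1/\sigma_\theta$. Theorem \ref{ThmB} and the arithmetic--geometric mean inequality give
$$g_\theta(\sigma_\theta)\geq\prod_ig_i(\sigma_i)^{\mu_i},\qquad\frac{\sigma_\theta'}{\sigma_\theta}\geq\prod_i\Big(\frac{\sigma_i'}{\sigma_i}\Big)^{\mu_i}.$$
Using the mean inequality once more, we find
$$2\sigma_\theta^{1-n}g_\theta(\sigma_\theta)\sigma_\theta'\geq\Big(\sigma_\theta\prod_i\Big(\frac{a_i}{\sigma_i}\Big)^{\mu_i}\Big)^{2-n}\geq\big((1-\theta)a_0+\theta a_1\big)^{2-n}.$$
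Integration over $(0,1)$ proves (iii).
\end{proof}

\end{document}
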